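\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\def\qed{\hfill\vrule width.25cm height.25cm depth0cm\smallskip}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Iterated Malliavin derivatives and the optimal regularity of the density of a multiple integral}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how singular the law of a multiple Wiener--It\^o integral of order $n\ge 2$ and variance one can be. The Carbery--Wright small ball inequality, the Davydov--Martynova total variation inequality and the Besov regularity of the density are known with the exponent $1/n$. We prove that they hold with the exponent $\min(1/2,2/n)$, and that this exponent is optimal for every $n$. The constants do not depend on the kernel or on the dimension, and they grow polynomially in $n$. The main step is a weak $L^2$ estimate for the ratio of two consecutive iterated Malliavin derivatives.
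\end{abstract}

{\bf 2020 AMS Classification Numbers:} 60H07, 60H05, 60E15.

\section{Introduction}

By a theorem of Shigekawa \cite{Sh}, every nonzero multiple Wiener--It\^o integral $F=I_n(f)$ has a density. Answering a question of Nourdin, Nualart and Poly \cite{NNP}, Nualart and Tudor \cite{NT} proved that a couple of multiple integrals of the same order has a density exactly when its covariance matrix is invertible. The corresponding lower bound for the expected Malliavin determinant was recently obtained, for all orders, by Kosov \cite{K4}. In these cases, then, the covariance decides whether a density exists.

In applications one also needs to know how much regularity the covariance guarantees. Suppose that $EF^2=1$, let $\rho$ be the density of $F$, and let $G$ be a sum of multiple integrals of orders at most $n$. The known estimates are
\begin{equation}\label{old}
\begin{gathered}
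P(|F-a|\le\varepsilon)\le C_n\varepsilon^{1/n},\qquad
\int_{\mathbb R}|\rho(x+a)-\rho(x)|\,dx\le C_n|a|^{1/n},\\
d_{TV}(F,G)\le C_n\|F-G\|_2^{1/n}.
\end{gathered}
\end{equation}
The first is the inequality of Carbery and Wright \cite{CW}. The second is due to Kosov \cite{K1}, after Bogachev, Kosov and Zelenov \cite{BKZ}. The third goes back to Davydov and Martynova \cite{DM}; see \cite{NPo}, and \cite{K2} for the form given here. A recent account can be found in \cite{KZ}. These estimates hold for all Gaussian polynomials of degree $n$ and variance one, and in that class the $n$th power of a Gaussian variable shows that they are sharp. That example, however, is not a multiple integral. Better bounds are known under additional hypotheses, for instance near the Gaussian law \cite{HMP}, but to our knowledge $1/n$ has remained the best exponent available on the whole $n$th chaos.

In this paper we find the true exponent. It is
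\[
\alpha_n=\min\Big(\frac12,\frac2n\Big),\qquad n\ge2.
\]
More precisely, we prove that there is a universal constant $c$ such that, for $F$ and $G$ as above,
\[
d_{TV}(F,G)\le n^c\,\|F-G\|_2^{\alpha_n}
\]
(Theorem \ref{main} below). It follows that, for every Borel set $A$ and all real $a$ and $t$,
\[
P(F\in A)\le n^c|A|^{\alpha_n},\qquad
\int_{\mathbb R}|\rho(x+a)-\rho(x)|\,dx\le n^c|a|^{\alpha_n},\qquad
|Ee^{itF}|\le n^c|t|^{-\alpha_n}.
\]
None of these exponents can be increased. Thus the exponents in (\ref{old}) improve for every $n\ge3$, and they double for $n\ge4$. For a couple of multiple integrals of order $n\ge4$ we obtain, as a consequence, the optimal small ball exponent and the optimal Fourier decay in terms of the covariance matrix.

As in \cite{NT}, we use all the iterated derivatives $D^{(m)}F$, together with the equation $\delta DF=nF$. The central estimate (Theorem \ref{ratio} and Remark \ref{rem1}) is
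\begin{equation}\label{jets}
P\Big(\|D^{(m)}F\|^2>\lambda^2\sum_{j=0}^{m-1}\|D^{(j)}F\|^2\Big)\le\frac{n^c}{\lambda^{2}},\qquad 2\le m\le n,\quad\lambda>0.
\end{equation}
For the $n$th power of a Gaussian variable this probability is of order $1/\lambda$. In other words, a polynomial can degenerate in codimension one, whereas a multiple integral degenerates only in codimension two. In a fixed dimension this phenomenon is known for solutions of elliptic equations, through the work of Cheeger, Naber and Valtorta \cite{CNV,NV}; see also Shen and Zhuge \cite{SZ}, who use Jacobians to study critical sets of harmonic functions. Those results depend on the dimension, and there is an obstacle to removing this dependence: a symmetric $d\times d$ matrix with trace zero can be at relative distance $d^{-1/2}$ from a matrix of rank one. We overcome it by replacing the trace with a nonlinear substitute whose Lipschitz constant is universal.

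Section 2 fixes the notation. In Section 3 we construct a vector field whose divergence is large where the derivatives of $F$ degenerate while staying close to rank one. In Section 4 we estimate the probability of degenerating far from rank one, and we deduce (\ref{jets}). Section 5 deals with the small values of $DF$. Section 6 contains the results on the density and the examples which show that they are optimal.

\section{Preliminaries}

We use the standard notation of the Malliavin calculus, for which \cite{N} and \cite{NPe} may be consulted. Let $W$ be an isonormal process over a separable Hilbert space $H$ with orthonormal basis $(e_i)$. We denote by $\mathcal H_n$ the $n$th Wiener chaos, by $D$ the derivative and by $\delta$ its adjoint. The total variation distance is
\[
d_{TV}(F,G)=\sup_A|P(F\in A)-P(G\in A)|=\frac12\sup_\varphi|E\varphi(F)-E\varphi(G)|,
\]
where $\varphi$ runs over the continuous functions bounded by one.

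Throughout, $n\ge2$. The letter $C$ stands for universal constants. We write $a\lesssim b$ if $a\le n^cb$ for a universal constant $c$. Since $n\ge 2$, this notation absorbs universal factors.

Our estimates will be proved in finite dimension and then extended by approximation. Until the end of Section 5, the probability space is $H=\mathbb R^d$, $d\ge2$, with the standard Gaussian measure, and $|\cdot|$ is the Euclidean (Hilbert--Schmidt) norm of a tensor. Then $D$ is the gradient, $\delta u=\langle x,u\rangle-\operatorname{div}u$, and
\[
\delta(\varphi u)=\varphi\,\delta u-\langle D\varphi,u\rangle,\qquad E(\varphi\,\delta u)=E\langle D\varphi,u\rangle .
\]
We apply these formulas only to locally Lipschitz functions and fields which, together with their first derivatives, have polynomial growth. Pointwise inequalities involving derivatives hold almost everywhere.

We fix $F\in\mathcal H_n$ with $EF^2=1$. Each component $U$ of $D^{(j)}F$ satisfies
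\begin{equation}\label{eigen}
\delta DU=(n-j)U .
\end{equation}
Given $\kappa>0$, we set
\[
A_m=|D^{(m)}F|,\qquad B_m=\Big(\kappa^2+\sum_{j=0}^mA_j^2\Big)^{1/2},\qquad R_m=\frac{B_m}{B_{m-1}},\qquad R=\max_{2\le m\le n}R_m,
\]
with $A_0=|F|$. Notice that $R_m\ge1$ and $R_{n+1}=1$. By the Cauchy--Schwarz inequality, $|D(B_m^2)|\le2B_mB_{m+1}$. Therefore
\begin{equation}\label{log}
|D\log B_m|\le R_{m+1}\ \ (m\ge0),\qquad |D\log R_m|\le2R\ \ (m\ge2),\qquad|D\log R|\le2R .
\end{equation}
Since $A_n=\sqrt{n!}\ge1$, and $A_m^2=(1-R_m^{-2})B_m^2$, we also have
\begin{equation}\label{low}
B_2^{-1}\le R_3\cdots R_n\le R^{n-2},\qquad\mbox{and}\qquad B_m\le2A_m\ \mbox{ whenever }R_m\ge2 .
\end{equation}

A {\it weight} is a finite sum $w$ of squares of polynomials of degree at most $n$, such that $Ew=1$ and $|Dw|\le2w$. The main example is $w=1$. We write $E_wY=E(wY)$, and $P_w$ for the associated probability. By duality,
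\begin{equation}\label{ibp}
E_w\big(\delta u-2|u|\big)\le0 .
\end{equation}
No constant below depends on $d$, $F$, $\kappa$ or $w$.

Finally, we recall three classical facts.
\begin{itemize}
\item[(a)] A Gaussian polynomial $J$ of degree at most $4$ satisfies $EJ^4\le9^4(EJ^2)^2$, by hypercontractivity. Hence, by the Paley--Zygmund inequality, $P(J^2\ge\frac12EJ^2)\ge q_0:=9^{-4}/4$.
\item[(b)] (B\'ezout) For $k$ polynomial equations in $k$ unknowns, the number of solutions at which the Jacobian does not vanish is at most the product of the degrees.
\item[(c)] If $Q$ is a polynomial of degree at most $n$ on $\mathbb R^3$, the maximum of $Q^2$ on the sphere $S^2$ is at most $(n+1)^2$ times its average. Indeed, the restrictions of these polynomials form a rotation invariant space of dimension $(n+1)^2$, whose reproducing kernel is constant on the diagonal.
\end{itemize}

\section{A divergence inequality for the iterated derivatives}

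Let $K$ be a Euclidean space. We consider the tensors $T=(T_{ij})_{1\le i,j\le d}$ with $T_{ij}=T_{ji}\in K$. For $T\ne0$, let $\sigma(T)\in[0,2]$ be the distance from $T/|T|$ to the set
\[
\{e\otimes e\otimes\beta:\ e\in\mathbb R^d,\ \beta\in K,\ |e|=|\beta|=1\},
\]
and let
\[
b(T)=\frac1{|T|^2}\sum_{i,j,l}\langle T_{il},T_{jl}\rangle\,T_{ij}\in K .
\]
We put $\sigma(0)=0$ and $b(0)=0$. When $\sigma(T)=0$, the vector $b(T)$ is the trace of $T$. For $V=(V_i)\in K^d$ we define $\xi=\xi(V,T)\in\mathbb R^d$ and $T\xi\in K^d$ by
\[
\xi_i=\langle V_i,b(T)\rangle-\sum_l\langle V_l,T_{li}\rangle,\qquad(T\xi)_j=\sum_i\xi_iT_{ij}.
\]
For a linear map $L$, let $\tau(L)$ be its Hilbert--Schmidt distance to the maps of rank at most one. This applies to $T$, seen as a map from $\mathbb R^d$ to $K^d$.

\begin{lemma}\label{alg}
The map $b$ is Lipschitz, $|b(T)|\le|T|$ and $|\xi|\le2|V||T|$. Moreover, for $T\ne0$,
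\[
\|b'(T)\|_{\rm op}\le1+C\sigma(T),\qquad|T\xi|\le C\sigma(T)|V||T|^2,\qquad\tau(T)\ge\tfrac13\sigma(T)|T| .
\]
\end{lemma}
{\bf Proof: } By homogeneity we may take $|T|=|V|=1$. The sum in the definition of $b$ is the restriction to the diagonal of a trilinear map of norm at most one. This gives the bounds for $|b|$ and $|\xi|$. It also shows that $b'$ and $b''$ are bounded by $C$ on the unit sphere. So $b$ is Lipschitz, and the maps $T\mapsto b'(T)$ and $T\mapsto T\xi(V,T)$ are $C$-Lipschitz on the unit sphere.

It is therefore enough to check the first two displayed inequalities when $\sigma(T)=0$. After a rotation, $T=e_1\otimes e_1\otimes\beta$ and $b(T)=\beta$. In the direction $Z$, the derivative of the sum is $Z_{11}+2\langle Z_{11},\beta\rangle\beta$, and that of $|T|^{-2}$ is $-2\langle Z_{11},\beta\rangle$. Thus $b'(T)Z=Z_{11}$, and $\|b'(T)\|_{\rm op}=1$. Also $\xi_1=0$, so that $T\xi=0$.

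For the last inequality, rotate so that a closest map of rank at most one vanishes on $e_1^\perp$. Then $\sum_{i\ne1}\sum_j|T_{ij}|^2\le\tau(T)^2$. By symmetry, $|T-e_1\otimes e_1\otimes T_{11}|\le\sqrt2\,\tau(T)$. Replacing $T_{11}$ by a closest unit vector gives $\sigma(T)\le2\sqrt2\,\tau(T)$. \qed

For $2\le m\le n$ we use this construction with
\[
K=H^{\otimes(m-2)},\qquad U=D^{(m-2)}F,\qquad V_i=\partial_iU,\qquad T_{ij}=\partial_i\partial_jU,
\]
and we write $\sigma_m=\sigma(T)$ and $\xi^{(m)}=\xi(V,T)$. Here $|V|=A_{m-1}$, and $|T|=A_m$ is positive almost everywhere.

\begin{lemma}\label{div}
For $2\le m\le n$,
\begin{equation}\label{dxi}
\delta\xi^{(m)}\ge A_m^2-(1+C\sigma_m)A_{m-1}A_{m+1}-n\big(A_{m-2}A_m+A_{m-1}^2\big).
\end{equation}
Moreover, the field $v=\sum_{m=2}^n(m-1)B_{m-1}^{-2}\,\xi^{(m)}$ satisfies
\begin{equation}\label{dv}
|v|\le n^2R,\qquad\delta v\ge\frac12R^2-CnR\sum_{m=2}^n\sigma_mR_m-Cn^3R .
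\end{equation}
\end{lemma}
{\bf Proof: } Put $k=n-m+2$ and $\xi=\xi^{(m)}$. Applying (\ref{eigen}) to $U$ and to each $V_l$, we get
\[
\delta\xi=k\langle U,b(T)\rangle-\sum_i\langle V_i,b'(T)\partial_iT\rangle-(k-1)|V|^2+|T|^2 .
\]
Since $\sum_i|\partial_iT|^2=A_{m+1}^2$, Lemma \ref{alg} gives (\ref{dxi}).

Let $v_m=B_{m-1}^{-2}\xi$. Then $|v_m|\le2R_m$, which proves the bound for $|v|$. Next,
\[
\delta v_m=B_{m-1}^{-2}\,\delta\xi+B_{m-1}^{-4}\langle D(B_{m-1}^2),\xi\rangle,
\]
and, by Lemma \ref{alg} and (\ref{log}),
\[
|\langle D(B_{m-1}^2),\xi\rangle|=|2\langle V,T\xi\rangle+\langle D(B_{m-2}^2),\xi\rangle|\le C\sigma_mA_{m-1}^2A_m^2+4B_{m-1}^3A_m .
\]
Using (\ref{dxi}) and $A_m^2/B_{m-1}^2=R_m^2-1$, we obtain
\begin{align*}
\delta v_m&\ge R_m^2-R_mR_{m+1}-C\sigma_mR_mR-CnR\\
&\ge\tfrac12(R_m^2-R_{m+1}^2)-C\sigma_mR_mR-CnR .
\end{align*}
Since $R_{n+1}=1$, we have $\sum_{m=2}^n(m-1)(R_m^2-R_{m+1}^2)=\sum_{m=2}^nR_m^2-(n-1)\ge R^2-n$. This proves (\ref{dv}). \qed

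The next proposition reduces the study of $R$ to the events where some derivative is far from rank one.

\begin{prop}\label{hardy}
There is a universal constant $c_0\in(0,1]$ with the following property. Set
\[
\eta=c_0n^{-2},\qquad\Omega_m=\{\sigma_m\ge\eta,\ R_m\ge\eta R\}.
\]
Then every locally Lipschitz function $\psi$ with $0<\psi\le1$ and $|D\psi|\le6\eta R\psi$ satisfies
\[
E_w(\psi R^2)\lesssim1+\sum_{m=2}^nE_w(\psi R^2\one_{\Omega_m}).
\]
\end{prop}
{\bf Proof: } We have $\sigma_mR_m\le2\eta R+2R\one_{\Omega_m}$. By (\ref{dv}),
\[
\delta(\psi v)-2|\psi v|\ge\psi\Big(\frac12R^2-Cn^2\eta R^2-Cn^3R-CnR^2\sum_{m=2}^n\one_{\Omega_m}\Big).
\]
Choose $c_0$ so that $Cn^2\eta\le\frac18$, use $Cn^3R\le\frac18R^2+2C^2n^6$, and apply (\ref{ibp}). \qed

The notation $\eta$ and $\Omega_m$ is kept for the rest of the paper. Notice that $1/\eta\lesssim1$.

\section{The ratio of two consecutive derivatives}

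When $\sigma_m$ is not small, the map $D^{(m-1)}F$ has a large two-dimensional Jacobian. We bound this Jacobian by counting preimages on a random two-dimensional sphere. The analogous use of random circles is familiar, in particular from Kane's bound for the Gaussian surface area of polynomial level sets \cite{Ka}.

\begin{lemma}\label{area}
Let $2\le m\le n$, and let $M$ be a positive function such that $M^4$ is a polynomial of degree at most $4n$. For $s,\theta>0$, consider the event
\[
S=\Big\{\sigma_m\ge\theta,\quad A_{m-1}\le sM,\quad A_{m-1}|D\log M|\le\frac\theta6A_m\Big\}.
\]
Then $E_w(A_m^2M^{-2}\one_S)\lesssim s^2/\theta^2$.
\end{lemma}
{\bf Proof: } Let $V=D^{(m-1)}F$ and $\Psi=V/M$. We have $M\,D\Psi=D^{(m)}F-D\log M\otimes V$. By Lemma \ref{alg}, $\tau(D\Psi)\ge\theta A_m/(6M)$ on $S$. So it suffices to prove that
\begin{equation}\label{ar1}
E_w\big(\tau(D\Psi)^2\one_{\{|\Psi|\le s\}}\big)\lesssim s^2 .
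\end{equation}

Take independent standard Gaussian vectors $X_1,X_2,X_3$ in $\mathbb R^d$ and $Z_1,Z_2$ in $H^{\otimes(m-1)}$. For $t\in\mathbb R^3$ put $X_t=\sum_it_iX_i$. Define
\[
\Phi:S^2\to\mathbb R^2,\qquad\Phi(t)=\big(\langle\Psi(X_t),Z_1\rangle,\langle\Psi(X_t),Z_2\rangle\big).
\]
Fix $t\in S^2$ and an orthonormal basis $t',t''$ of the tangent plane. The vectors $X_t$, $Y_1=X_{t'}$ and $Y_2=X_{t''}$ are independent and standard Gaussian. The Jacobian of $\Phi$ at $t$ is
\[
J(t)=\det\big(\langle D\Psi(X_t)Y_j,Z_k\rangle\big)_{j,k=1,2}.
\]
Condition on $X_t$. Let $a_1\ge a_2\ge\cdots$ be the singular values of $D\Psi(X_t)$, and write $\tau^2=\tau(D\Psi(X_t))^2=\sum_{i\ge2}a_i^2$. Then $J(t)$ is a Gaussian polynomial of degree at most four. By the Cauchy--Binet formula, its second moment is
\[
4\sum_{i<j}a_i^2a_j^2=2\sum_ia_i^2\sum_{j\ne i}a_j^2\ge2\tau^4 .
\]
By fact (a), $|J(t)|\ge\tau^2$ with conditional probability at least $q_0$. Let $\Delta$ be the disc $\{|y|^2\le4s^2/q_0\}$. If $|\Psi(X_t)|\le s$, Markov's inequality shows that $\Phi(t)\notin\Delta$ with conditional probability at most $q_0/2$. Hence, for every $t\in S^2$,
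\begin{equation}\label{ar2}
\frac{q_0}2E_w\big(\tau(D\Psi)^2\one_{\{|\Psi|\le s\}}\big)\le E\big(w(X_t)\,|J(t)|\,\one_\Delta(\Phi(t))\big).
\end{equation}

Now fix all five Gaussian vectors, and $y\in\mathbb R^2$. If $\Phi(t)=y$ and $J(t)\ne0$, then $(t,z)=(t,M(X_t))$ is a nondegenerate solution in $\mathbb R^4$ of the polynomial system
\[
|t|^2=1,\qquad z^4=M^4(X_t),\qquad\langle V(X_t),Z_k\rangle=y_kz\quad(k=1,2).
\]
Indeed, near this point the first two equations define, with independent differentials, the graph of $M(X_t)$ over $S^2$. On this graph the last two read $z(\Phi(t)-y)=0$. By fact (b), there are at most $2(4n)^3$ such points $t$. The area formula then gives
\[
\int_{S^2}|J(t)|\,\one_\Delta(\Phi(t))\,dt\le2(4n)^3|\Delta|\lesssim s^2 .
\]
By fact (c), $E\max_{t\in S^2}w(X_t)\le(n+1)^2$. Integrating (\ref{ar2}) over $S^2$ proves (\ref{ar1}). \qed

\begin{theorem}\label{ratio}
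For every $\lambda>0$ we have $P_w(R>\lambda)\lesssim\lambda^{-2}$.
\end{theorem}
{\bf Proof: } We first show that, for $2\le m\le n$,
\begin{equation}\label{om}
P_w\big(\Omega_m\cap\{\lambda\le R\le2\lambda\}\big)\lesssim\lambda^{-2}.
\end{equation}
This is trivial if $\lambda<2/\eta$, so let $\lambda\ge2/\eta$. Set
\[
\mu=\frac{\eta^2\lambda}{12},\qquad M^2=\sum_{j=m-1}^n\mu^{-2(j-m+1)}A_j^2,\qquad z=\frac{A_m}{\mu M}\le1 .
\]
The function $M$ is positive, and $|D\log M|\le\mu$ by the Cauchy--Schwarz inequality. On the event in (\ref{om}) we have $R_m\ge\eta\lambda\ge2$, so $B_m\le2A_m$ by (\ref{low}). Consequently,
\[
\mu A_{m-1}\le\frac{\mu B_m}{R_m}\le\frac\eta6A_m,\qquad A_j\le B_j\le2(2\lambda)^{j-m}A_m\quad(j\ge m).
\]
It follows that
\[
\frac1z\le1+2\sum_{i=0}^{n-2}\Big(\frac{24}{\eta^2}\Big)^i\le\Big(\frac{24}{\eta^2}\Big)^n .
\]
The event is therefore covered by at most $1+n\log_2(24/\eta^2)\lesssim1$ pieces of the form $s/2<z\le s$. On each piece, $A_{m-1}\le A_m/\mu\le sM$ and $A_m/M\ge\mu s/2$. By Lemma \ref{area} with $\theta=\eta$, each piece has probability $\lesssim\mu^{-2}\lesssim\lambda^{-2}$. This proves (\ref{om}).

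Now let $\lambda>0$ and $\psi=\min(R/\lambda,\lambda/R)^\eta$. By (\ref{log}), Proposition \ref{hardy} applies. We split according to $2^j\lambda\le R<2^{j+1}\lambda$ and use (\ref{om}), to get
\[
E_w(\psi R^2)\lesssim1+\sum_{j\in\mathbb Z}2^{-\eta|j|}\lesssim1 .
\]
Hence $P_w(\lambda\le R\le2\lambda)\lesssim\lambda^{-2}$ for every $\lambda>0$. A dyadic summation completes the proof. \qed

\begin{remark}\label{rem1}
Taking $w=1$ and letting $\kappa\to0$, we obtain (\ref{jets}) in finite dimension. For general $H$, approximate $F$ by its normalized conditional expectations given $W(e_1),\dots,W(e_d)$. They belong to $\mathcal H_n$, and they converge to $F$ in $L^2$ with all their derivatives.
\end{remark}

Put $\Theta(y)=\min(y,y^{5/2})$. Integrating the tail bound of Theorem \ref{ratio} gives, for $0<q<2$, $r>0$ and every event $A$,
\begin{equation}\label{cons}
E_wR^q\lesssim\frac1{2-q},\qquad E_w\Theta(rR)\lesssim r^2,\qquad E_w(R\one_A)\lesssim P_w(A)^{1/2}.
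\end{equation}

\section{Small values of the first derivative}

In this section we fix $\varepsilon\in(0,1]$, and we choose $\kappa$ in terms of $\varepsilon$. Set
\[
p=\max(n,4),\qquad r=\varepsilon^{1/p},\qquad\kappa=r^{p-2},
\]
so that $r^2=\varepsilon^{\alpha_n}$. We also write
\[
N=B_2,\qquad\ell=\sqrt{\varepsilon/N},\qquad h=\Big(1+\frac{A_1^2}{\varepsilon N}\Big)^{-1/2},\qquad T=D^{(2)}F .
\]
Our aim is to bound the probability of the event $\{A_1^2\le\varepsilon N\}=\{h^2\ge\frac12\}$. From $N\ge\kappa$ and (\ref{low}) we get
\begin{equation}\label{ell}
hA_1\le\ell N,\qquad\ell\le\min\big(r,\sqrt\varepsilon\,R^{(n-2)/2}\big),\qquad\frac{\kappa^2}{N^2}\le\min(1,rR)^4\le\Theta(rR).
\end{equation}
Furthermore, $|D\log N|\le R$, $h^2A_1^2/(\varepsilon N)=1-h^2$ and
\begin{equation}\label{dh}
Dh=-\frac{h^3}{\varepsilon N}\,T\,DF+\frac12h(1-h^2)D\log N .
\end{equation}
In particular,
\begin{equation}\label{dh2}
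|\langle Dh,DF\rangle|\le h(A_2+RA_1),\qquad\langle Dh,T\,DF\rangle\ge-h(1-h^2)A_2^2-hRA_1A_2 .
\end{equation}

\begin{lemma}\label{vdc}
If $\omega=1$ or $\omega=1/R_2$, then $E_w(\omega h^3)\lesssim r^2+E_w(\omega R\ell)$.
\end{lemma}
{\bf Proof: } Consider the fields
\[
u_1=-\omega hN^{-2}\,T\,DF,\qquad u_2=\omega h^3N^{-2}F\,DF .
\]
Both have norm at most $\omega\ell$. By (\ref{eigen}), $\delta(T\,DF)=(n-1)A_1^2-A_2^2$ and $\delta(F\,DF)=nF^2-A_1^2$. Since $|D\log(\omega N^{-2})|\le4R$, it follows from (\ref{dh2}) that
\begin{align*}
\delta u_1&\ge\omega N^{-2}\big(h^3A_2^2-nhA_1^2-5hRA_1A_2\big),\\
\delta u_2&\ge\omega h^3N^{-2}\big(nF^2-A_1^2-3|F|A_2-7R|F|A_1\big).
\end{align*}
We use $3|F|A_2\le F^2+3A_2^2$, $n\ge2$ and $hA_1\le\ell N$. For $u=4u_1+u_2$ this gives
\[
\delta u-2|u|\ge\omega h^3\,\frac{F^2+A_1^2+A_2^2}{N^2}-Cn\,\omega R\ell\ge\omega h^3-\frac{\kappa^2}{N^2}-Cn\,\omega R\ell .
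\]
We conclude by (\ref{ibp}), (\ref{ell}) and (\ref{cons}). \qed

Lemma \ref{vdc} with $\omega=1$ will be sufficient when $n\ne4$. For $n=4$ the exponents $1/2$ and $2/n$ coincide, and the next two lemmas are needed to avoid a logarithmic factor.

\begin{lemma}\label{four1}
If $n=4$, then $P_w(A_1^2\le\varepsilon N,\ R_2\le40)\lesssim r^2$.
\end{lemma}
{\bf Proof: } Let $\psi=(R_3/(R_2R))^\eta\le1$. By (\ref{low}), $\ell\le r^2(R_3R_4)^{1/2}$. Since $\eta\le\frac12$,
\[
\frac{R\ell}{R_2}\le r^2R^2\Big(\frac{R_3}{R_2R}\Big)^{1/2}\le r^2\psi R^2 .
\]
By Lemma \ref{vdc} with $\omega=1/R_2$, it suffices to show that $E_w(\psi R^2)\lesssim1$. In view of (\ref{log}), Proposition \ref{hardy} applies to $\psi$, so we only have to integrate over the events $\Omega_m$.

On the event $\{R_2\ge\eta^2R/12\}$, which contains $\Omega_2$, we have $\psi R^2\lesssim R^{2-\eta}$. Its contribution is $\lesssim1$ by (\ref{cons}). There remain the events $\Omega_m'=\Omega_m\cap\{R_2<\eta^2R/12\}$ for $m=3,4$. On $\Omega_m'$ we have $R_m\ge\eta R\ge2$, hence
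\[
B_m\le2A_m,\qquad A_{m-1}R_2\le\frac\eta6A_m .
\]
Take $M=B_1$ if $m=3$, and $M=(B_1B_4)^{1/2}$ if $m=4$. In both cases $|D\log M|\le R_2$, because $R_5=1$. Put $z=B_{m-1}/M$. On $\Omega_m'\cap\{s/2<z\le s\}$ we have $A_{m-1}\le sM$ and $A_m/M\ge R_mz/2\ge\eta Rs/4$. So Lemma \ref{area} gives
\begin{equation}\label{carl}
E_w\big(R^2\one_{\Omega_m'\cap\{s/2<z\le s\}}\big)\lesssim1\qquad\mbox{for every }s>0 .
\end{equation}
If $m=3$, then $z=R_2\ge1$ and $R_3/(R_2R)\le1/z$. If $m=4$, then $z^2=R_2R_3/R_4$, and on $\Omega_4'$
\[
\frac{R_3}{R_2R}\le z^2,\qquad\frac{R_3}{R_2R}\le\frac{R}{R_2R_3}\le\frac1{\eta z^2}.
\]
In both cases $\psi\lesssim\min(z,1/z)^\eta$ on $\Omega_m'$. We conclude by summing (\ref{carl}) over $s=2^j$, $j\in\mathbb Z$, with the factors $2^{-\eta|j|}$. \qed

\begin{lemma}\label{four2}
If $n=4$, then $P_w(A_1^2\le\varepsilon N,\ R_2\ge40)\lesssim r^2$.
\end{lemma}
{\bf Proof: } Let $\zeta=\min(1,(R_2/20-1)_+)$ and $g=\zeta h$. Since $g^4\ge\frac14$ on the event in question, it suffices to prove that $E_wg^4\lesssim r^2$.

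Write $\xi=\xi^{(2)}$, and recall that $|\xi|\le2A_1N$. By (\ref{log}), $|D\zeta|\le4R$. On $\{\zeta>0\}$ we have $B_1\le N/20$, so that $A_2\ge N/2$ and, by (\ref{dxi}),
\[
N^{-2}\delta\xi\ge\frac12-\frac{CRA_1}N .
\]
By (\ref{dh}) and the bound for $T\xi$ in Lemma \ref{alg},
\[
|\langle Dh,\xi\rangle|\le C\sigma_2hN^2+hR|\xi| .
\]
Since $hA_1\le rN$, the field $u=g^4N^{-2}\xi$ satisfies
\[
\delta u-2|u|\ge\tfrac12g^4-C_1\sigma_2g^4-C_1g^3rR
\]
with a universal constant $C_1$. Distinguishing the cases $g\ge8C_1rR$ and $g<8C_1rR$, and using $g\le1$, we see that $C_1g^3rR\le\frac18g^4+C\Theta(rR)$. With $\theta=1/(8C_1)$, (\ref{ibp}) and (\ref{cons}) therefore give
\[
E_wg^4\lesssim r^2+E_w(g^4\one_{\{\sigma_2\ge\theta\}}).
\]

If $\zeta>0$ and $A_1R>\theta A_2/6$, then $g\le rN/A_1\le12rR/\theta$. Hence $g^4\le C\Theta(rR)$, and this part contributes $\lesssim r^2$. For the other part, let $0<y<1$. The inequality $g>y$ implies $A_1\le(r/y)N$ and $A_2\ge N/2$. By Lemma \ref{area} with $m=2$ and $M=N$,
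\[
P_w\big(g>y,\ \sigma_2\ge\theta,\ A_1R\le\theta A_2/6\big)\lesssim r^2/y^2 .
\]
Integrating against $4y^3\,dy$ on $(0,1)$ finishes the proof. \qed

\begin{prop}\label{grad}
For every $n\ge2$,
\[
P_w(A_1^2\le\varepsilon N)\lesssim r^2,\qquad E_wh^2\lesssim r^2,\qquad E_w(hR)\lesssim r .
\]
\end{prop}
{\bf Proof: } For $n=4$, the first estimate follows from Lemmas \ref{four1} and \ref{four2}. Otherwise, (\ref{ell}) gives
\[
R\ell\le r^2R^{3/2}\quad(n\le3),\qquad R\ell\le\min\big(rR,(rR)^{n/2}\big)\le\Theta(rR)\quad(n\ge5).
\]
The first estimate then follows from (\ref{cons}) and Lemma \ref{vdc} with $\omega=1$.

Let $0<y<1$ and $\varepsilon'=\varepsilon/y^2$. If $h>y$, then $A_1^2\le\varepsilon'N$. When $\varepsilon'\le1$, we apply the first estimate with $\varepsilon'$ in place of $\varepsilon$; this change only increases $\kappa$, and hence $N$. We get
\[
P_w(h>y)\lesssim(\varepsilon')^{\alpha_n}\le r^2/y .
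\]
The same bound is trivial when $\varepsilon'>1$. Thus $E_wh^2=\int_0^12yP_w(h>y)\,dy\lesssim r^2$. Finally, by (\ref{cons}),
\[
E_w(hR)=\int_0^1E_w(R\one_{\{h>y\}})\,dy\lesssim\int_0^1ry^{-1/2}\,dy=2r .
\]
\qed

\section{The density of a multiple integral}

We return to an arbitrary separable Hilbert space $H$. Recall that $\alpha_n=\min(1/2,2/n)$. The proof of our main result uses a regularized integration by parts, as in \cite{NPo} and \cite{BKZ}. Here the regularizing term is the random variable $\varepsilon N$ of the previous section.

\begin{theorem}\label{main}
There is a universal constant $c$ such that, for every $n\ge2$, every $F=I_n(f)$ with $EF^2=1$ and every $G\in\mathcal H_0\oplus\cdots\oplus\mathcal H_n$,
\[
d_{TV}(F,G)\le n^c\,\|F-G\|_2^{\alpha_n}.
\]
\end{theorem}
{\bf Proof: } We have to bound $E\varphi(G)-E\varphi(F)$ for $\varphi$ continuous with $|\varphi|\le1$. Approximating $F$ as in Remark \ref{rem1}, and $G$ by its conditional expectations, we may assume that $H=\mathbb R^d$. We may also assume that $Q=G-F$ is not zero. Set
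\[
Y=\Big(\sum_{j=0}^n|D^{(j)}Q|^2\Big)^{1/2},\qquad\varepsilon=\|Y\|_2,\qquad w=Y^2/\varepsilon^2 .
\]
Then $w$ is a weight. The chaos expansion of $Q$ shows that
\[
\varepsilon^2\le\sum_{j=0}^n\frac{n!}{(n-j)!}\,\|Q\|_2^2\le3\,n!\,\|Q\|_2^2 .
\]
Since $\alpha_n\le2/n$, this gives $\varepsilon^{\alpha_n}\lesssim\|Q\|_2^{\alpha_n}$. So it suffices to prove that $|E\varphi(G)-E\varphi(F)|\lesssim\varepsilon^{\alpha_n}$, and we may assume that $\varepsilon\le1$.

With the notation of Section 5, let
\[
u=\frac{DF}{A_1^2+\varepsilon N}=\frac{h^2}{\varepsilon N}\,DF .
\]
Then $\langle DF,u\rangle=1-h^2$. By (\ref{eigen}), (\ref{ell}) and (\ref{dh2}),
\begin{equation}\label{u}
\varepsilon|u|\le rh,\qquad\varepsilon|\delta u|\le(n+2)h^2+3rhR .
\end{equation}
Let $\Phi$ be a primitive of $\varphi$. We have
\[
\langle D(\Phi(G)-\Phi(F)),u\rangle=(\varphi(G)-\varphi(F))(1-h^2)+\varphi(G)\langle DQ,u\rangle .
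\]
Take expectations and integrate by parts on the left. Since $|\Phi(G)-\Phi(F)|\le Y$, $|DQ|\le Y$ and $Y\le\varepsilon(1+w)$, we obtain
\[
|E\varphi(G)-E\varphi(F)|\le2Eh^2+E\big((1+w)\,\varepsilon\,(|\delta u|+|u|)\big).
\]
By (\ref{u}) and Proposition \ref{grad}, applied with the two weights $1$ and $w$, the right-hand side is $\lesssim r^2=\varepsilon^{\alpha_n}$. \qed

\begin{corollary}\label{cor1}
Let $F=I_n(f)$ with $n\ge2$ and $EF^2=1$, and let $\rho$ be its density. With a universal constant $c$:
\begin{itemize}
\item[(i)] $\int_{\mathbb R}|\rho(x+a)-\rho(x)|\,dx\le n^c|a|^{\alpha_n}$ for all $a$, that is, $\rho$ lies in the Besov space $B^{\alpha_n}_{1,\infty}$.
\item[(ii)] $P(F\in A)\le n^c|A|^{\alpha_n}$ for every Borel set $A$. In particular, $\rho\in L^q(\mathbb R)$ for $1\le q<1/(1-\alpha_n)$.
\item[(iii)] $|Ee^{itF}|\le n^c|t|^{-\alpha_n}$ for all $t\ne0$.
\item[(iv)] If $n\ge4$, then $P(\|DF\|_H\le t)\le n^ct^{2/(n-1)}$ for all $t>0$.
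\end{itemize}
\end{corollary}
{\bf Proof: } Point (i) is Theorem \ref{main} for $G=F-a$. Point (iii) follows by taking $G=F+\pi/t$, since then $e^{itG}=-e^{itF}$.

For (ii), let $U$ be uniform on $[0,\varepsilon]$ and independent of $F$. The density of $F+U$ at $x$ is
\[
\varepsilon^{-1}P(x-\varepsilon<F\le x)\le\varepsilon^{-1}d_{TV}(F,F+\varepsilon)\lesssim\varepsilon^{\alpha_n-1}.
\]
Conditioning on $U$ gives $d_{TV}(F,F+U)\lesssim\varepsilon^{\alpha_n}$. Thus $P(F\in A)\lesssim\varepsilon^{\alpha_n}+|A|\varepsilon^{\alpha_n-1}$, and we let $\varepsilon\to|A|$. The choice $A=\{\rho>s\}$ gives $s|A|^{1-\alpha_n}\lesssim1$, whence the integrability of $\rho$.

For (iv), we may assume that $t\le1$ and, by Remark \ref{rem1}, that $H=\mathbb R^d$. Choose $\varepsilon$ in Section 5 so that $t=r^{n-1}$. Then $t^2=\varepsilon\kappa\le\varepsilon N$, and Proposition \ref{grad} applies. \qed

\begin{corollary}\label{cor2}
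Let $\mathbf F=(I_n(f),I_n(g))$, $n\ge2$, have an invertible covariance matrix $\Gamma$. Then, for $a\in\mathbb R^2$, $\varepsilon>0$ and $t\in\mathbb R^2\setminus\{0\}$,
\[
P(|\mathbf F-a|\le\varepsilon)\lesssim(\det\Gamma)^{-\alpha_n/4}\,\varepsilon^{\alpha_n},\qquad|Ee^{i\langle t,\mathbf F\rangle}|\lesssim\langle\Gamma t,t\rangle^{-\alpha_n/2}.
\]
\end{corollary}
{\bf Proof: } There is a unit vector $e$ such that $\langle e,\mathbf F\rangle$ has variance at least $(\det\Gamma)^{1/2}$. Apply Corollary \ref{cor1} to the normalizations of $\langle e,\mathbf F\rangle$ and $\langle t,\mathbf F\rangle$. \qed

For comparison, the small ball exponent obtained for couples in \cite{K3}, in a more general setting, is $2/(2n-1)$. The next example shows that our exponents are optimal.

\begin{example}\label{ex}
Let $X_1,X_2$ be independent standard Gaussian variables. The Hermite polynomial $H_n$ has a real critical point when $n\ge2$. If $a$ is the corresponding critical value, then $P(|H_n(X_1)-a|\le\varepsilon)$ is at least a positive constant times $\varepsilon^{1/2}$ for $\varepsilon\le1$.

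Next, put $Z=X_1+iX_2$ and
\[
\mathbf F=(F,G)=\frac{(\operatorname{Re}Z^n,\operatorname{Im}Z^n)}{\sqrt{2^{n-1}n!}} .
\]
Both components are homogeneous harmonic polynomials of degree $n$, so they belong to $\mathcal H_n$. Their covariance matrix is the identity, and
\[
P(|F|\le\varepsilon)\ge P(|\mathbf F|\le\varepsilon)=1-\exp\big(-(n!/2)^{1/n}\varepsilon^{2/n}\big).
\]
Moreover, $|D^{(m)}F|$ is a constant multiple of $|Z|^{n-m}$ for $1\le m\le n$.
\end{example}

Thus, for every $n\ge2$, the exponent in Corollary \ref{cor1} (ii) cannot be increased, even for intervals and even with a constant depending on $F$. The same is true of (i) and (iii). Indeed, (i) with an exponent $\beta<1$ implies (iii) with that exponent, and (iii) implies the bound for intervals by Esseen's inequality
\[
\sup_aP(|F-a|\le\varepsilon)\le C\varepsilon\int_{|t|\le1/\varepsilon}|Ee^{itF}|\,dt .
\]
The second half of the example also shows that the exponents are optimal in (\ref{jets}), in Corollary \ref{cor1} (iv) and, for $n\ge4$, in Corollary \ref{cor2}. It shows as well that the factor $n^c$ in Corollary \ref{cor1} (ii) cannot be replaced by $o(n)$. We have not tried to find the best value of $c$.

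\begin{remark}
The exponent in Theorem \ref{main} remains optimal if $G$ is required to lie in $\mathcal H_n$, as in \cite{DM}. Let $F'$ be an independent copy of $F$, and suppose that $d_{TV}(F,F+sF')=O(s^\beta)$ as $s\to0$, for some $\beta\in(\alpha_n,1)$. Let $\chi$ be the characteristic function of $F$, and fix $t_0>0$ with $\chi(t_0)\ne1$. Taking $s=t_0/t$ gives $|\chi(t)|\,|1-\chi(t_0)|=O(t^{-\beta})$ as $t\to\infty$. By Esseen's inequality, this fails for one of the two random variables of Example \ref{ex}.
\end{remark}

\begin{remark}
Corollary \ref{cor1} also gives a dimension-free sublevel set estimate for spherical harmonics. Let $\nu$ be the uniform probability on $S^{d-1}$, and let $Y$ be a spherical harmonic of degree $n\ge2$ with $\int Y^2d\nu=1$. For a standard Gaussian vector $X$, the variable $F=|X|^nY(X/|X|)$ lies in $\mathcal H_n$, and $\|F\|_2\ge d^{n/2}$. Since $P(|X|^2\le2d)\ge\frac12$,
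\[
\nu(|Y|\le\varepsilon)\le2P\big(|F|\le2^{n/2}\varepsilon\|F\|_2\big)\lesssim\varepsilon^{\alpha_n}.
\]
\end{remark}

\end{document}
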